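\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}
\calclayout

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\homd}{\mathsf Q}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\L}{\operatorname{L}}
\newcommand{\Cc}{\operatorname{C}_c^\infty}
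\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}

\title[Sharp transfer of regularity at the $\L^1$ endpoint]{Sharp transfer of regularity for kinetic equations at the $\L^1$ endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove the sharp $\L^1$ endpoint of the Bouchut--H\"ormander estimate. If $\nabla_vf$ and $S_0$ are finite measures and $(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot S_0$, then $f$ has Besov regularity $\dot{\mathrm B}^{1/3}_{1,3}$ in $x$. The summability index $3$ cannot be lowered in any dimension. Earlier estimates give the index $\infty$ in $\L^1$ and the index $2$ in $\L^p$ for $1<p\le2$. We also find the sharp index for Kolmogorov chains of every length and for the kinetic operator of the multi-dimensional Burgers equation. The proof combines kinetic mollification with a martingale built from the direction of the measure $(\nabla_vf,S_0)$.
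\end{abstract}

\maketitle

\section{Introduction}

Much of the regularity theory of kinetic equations rests on one mechanism: free transport converts smoothness in the velocity $v$ into smoothness in the position $x$. Let $f=f(t,x,v)$ satisfy
\begin{equation}\label{eq:kin}
(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot S_0\qquad\text{on }\R^{1+2d},
\end{equation}
with $\nabla_vf$ and $S_0$ in $\L^p_{t,x,v}$. With $\Delta_x^hf=f(t,x+h,v)-f(t,x,v)$, the gain in $x$ is measured by the Besov seminorms
\[
\|f\|_{\dot{\mathrm B}^{1/3}_{p,q}}
=\left(\int_0^\infty\Bigl(\ell^{-\frac13}\sup_{|h|\le\ell}\|\Delta_x^hf\|_{\L^p_{t,x,v}}\Bigr)^q\frac{\dd\ell}{\ell}\right)^{1/q}.
\]
Scaling singles out the order $\frac13$ but gives no information on $q$. This index limits the number of scales at which $f$ can be as rough as scaling allows.

That there is a gain at all was discovered by H\"ormander \cite{Hor}. For $p=2$ his commutator argument reaches the order $\frac13$ with $q=\infty$; see \cite{AAMN}. Bouchut \cite{Bou} proved that
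\[
\|D_x^{1/3}f\|_{\L^p}\lesssim\|\nabla_vf\|_{\L^p}^{\frac23}\|S_0\|_{\L^p}^{\frac13},\qquad1<p<\infty,
\]
which gives $q=\max\{2,p\}$. Other proofs and extensions can be found in \cite{AIN,AN}, and related $\L^2$ inequalities in \cite{Aus}. Niebel \cite{Nie} derived Bouchut's estimate in physical space, by mollifying along the critical trajectories of \cite{DMNZ}. His argument also covers $p=1$, where it gives $q=\infty$; see \cite[Theorem 3.1 and Remark 3.3]{Nie}. As far as we know, no finite index has been established for $p=1$. The singular integral and Littlewood--Paley estimates which sum the scales for $p>1$ fail there.

The case $p=1$ arises in the kinetic formulation of scalar conservation laws \cite{LPT}, where $\partial_vf$ and the entropy production $S_0$ are measures. For solutions of Burgers' equation with finite entropy production, Jabin and Perthame \cite{JP} obtained every order below $\frac13$, and Golse and Perthame \cite{GP} obtained $\mathrm B^{1/3}_{3,\infty}$. De Lellis and Westdickenberg \cite{DW} showed that the order $\frac13$ cannot be improved, and that $\mathrm B^{1/3}_{p,q}$ fails for $q<p<3$. The proof in \cite{GP} is one-dimensional and uses a monotonicity property of $f$.

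The closest precedent for our result comes from metric geometry. For $d=1$ the kinetic group is the Heisenberg group. A theorem of Naor and Young \cite{NY} says that if $\partial_vf$ and $(\partial_t+v\partial_x)f$ are both in $\L^1$, then $f$ has regularity $\dot{\mathrm B}^{1/2}_{1,4}$ in $x$, and that the index $4$ is optimal. Their proof passes to level sets by the coarea formula and then decomposes surfaces. This reduction is not available for \eqref{eq:kin}, because the chain rule would produce the product $S_0\cdot\nabla_vf$ of two measures.

\medskip

We settle the case $p=1$ of \eqref{eq:kin}. In every dimension,
\begin{equation}\label{eq:intro}
\int_0^\infty\sup_{|h|\le\ell}\|\Delta_x^hf\|_{\L^1_{t,x,v}}^3\frac{\dd\ell}{\ell^2}
\le C(d)\,\|\nabla_vf\|_{\cM}^2\,\|S_0\|_{\cM},
\end{equation}
where $\|\cdot\|_{\cM}$ is the total variation norm. No estimate with an index $q<3$ holds, even for test functions. So the best index jumps at $p=1$. These statements are Corollary \ref{cor:mult} and Theorem \ref{thm:sharp}.

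We work on a class of nilpotent groups, which shows where the number $3$ comes from. Consider a direction obtained by commuting $a$ velocity derivatives with $b$ copies of the transport field. Theorem \ref{thm:main} gives, in this direction,
\[
\text{the order }\ \frac1{a+2b}\qquad\text{with the index }\ q=\frac{a+2b}{b}.
\]
The estimate \eqref{eq:intro} is the case $a=b=1$.

The idea is as follows. We average the direction of $(\nabla_vf,S_0)$ over shrinking cells, with respect to the total variation of this measure. The averages $(\xi,\eta)$ form a bounded martingale, so they are nearly constant on most scales. If the direction is constant and $\kappa=\xi\cdot\eta\ne0$, then $S_0=A\nabla_vf$ for a constant matrix $A$ with definite symmetric part. Hence $f$ solves a forward or backward Kolmogorov equation and is smooth. Regularity is therefore lost only when the martingale moves, and mostly near the cone $\kappa=0$, where that equation degenerates. A step of size $\epsilon$ in $\kappa$, taken from $|\kappa|\approx\epsilon$, contributes $\epsilon^{1/3}$ at one scale. On average there are at most about $1/\epsilon$ such steps, which suggests $q=3$. To reach this value without logarithmic losses, we let the shape of the cells depend on the martingale, and we compare the martingale with an independent copy of itself.

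Several ingredients are borrowed. Lemma \ref{lem:rep} is a variant of the formula for the mollification defect in \cite{Nie}. Like \cite{AIN,AN}, and unlike \cite{Nie}, we use a fundamental solution, since we need $S_0$ and $\nabla_vf$ to cancel. Convexity increments of martingales were used for $\L^1$ embeddings in \cite{ASW}. Our cells combine the description of stochastic localisation by noisy observations \cite{Eld,EM} with the padding property of random partitions \cite{LN}. Their shapes follow the principle of intrinsic scaling \cite{DiB}. The weights $\epsilon_j$ below are frequency envelopes \cite{Tao}, and the use of two copies is modelled on Glimm's interaction functional \cite{Gli}. The examples in Section \ref{sec:sharp} are Riesz products of bumps, in the spirit of the multiscale examples of \cite{NY}.

Section \ref{sec:tools} sets up the groups and proves three lemmas. The estimate is proved in Section \ref{sec:main} and its optimality in Section \ref{sec:sharp}.

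All functions are real-valued. Inequalities between symmetric matrices are meant in the sense of quadratic forms. The constants in $\lesssim$, $\gtrsim$ and $\approx$ depend only on the group, on $a$ and $b$, and on a choice of norm made below. For the kinetic group they depend only on $d$.

\section{Kinetic mollification and intrinsic shapes}\label{sec:tools}

\subsection{Groups of kinetic type}

Let $(\G,\circ)$ be a connected, simply connected nilpotent Lie group. Its Haar measure $\vol$ is invariant under left translations, right translations and inversion. Suppose that its Lie algebra $\g$ of left-invariant vector fields is generated by linearly independent fields $X_0,X_1,\dots,X_d$. We write $\nabla=(X_1,\dots,X_d)$ and $\nabla\cdot V=\sum_{i=1}^dX_iV_i$. We say that $\G$ is of \emph{kinetic type} if the following holds.
\begin{enumerate}[itemsep=0.1cm]
\item[\textbf{(G1)}] The fields $X_1,\dots,X_d$ commute with each other.
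\item[\textbf{(G2)}] For every $\tau\ne0$ and every invertible $d\times d$ matrix $E$, there is an automorphism $\Lambda_{\tau,E}$ of $\g$, and hence of $\G$, which maps $X_0$ to $\tau X_0$ and $w\cdot\nabla$ to $(Ew)\cdot\nabla$ for all $w\in\R^d$.
\end{enumerate}

Fix integers $a,b\ge1$. Let $\g_{a,b}$ be the span of the iterated commutators with $a$ entries from $X_1,\dots,X_d$ and $b$ entries equal to $X_0$. We fix a norm on $\g_{a,b}$ and set
\begin{equation}\label{eq:exp}
D=a+2b,\qquad q=\frac Db,\qquad\gamma=\frac aD,\qquad\text{so that}\quad\frac1{q'}=1-\frac1q=\frac{1+\gamma}2 .
\end{equation}
For $h\in\g_{a,b}$ and $\ell>0$ let
\[
\Delta^hf(z)=f(z\circ\exp h)-f(z),\qquad
\omega_f(\ell)=\sup_{h\in\g_{a,b},\ |h|\le\ell}\|\Delta^hf\|_{\L^1}.
\]

\begin{example}\label{ex:groups}
In the following cases $X_i=\partial_{v_i}$ for $i\ge1$. The fields generate a simply transitive action of a nilpotent group, whose Haar measure is Lebesgue measure.
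\begin{enumerate}[(i)]
\item The kinetic group: $X_0=\partial_t+v\cdot\nabla_x$ and $(t,x,v)\circ(s,y,w)=(t+s,x+y+sv,v+w)$. Here $\Lambda_{\tau,E}(t,x,v)=(\tau t,\tau Ex,Ev)$. For $a=b=1$ we have $\Delta^h=\Delta^h_x$ and $D=q=3$.
\item Kolmogorov chains: $X_0=\partial_t+v\cdot\nabla_{x_1}+x_1\cdot\nabla_{x_2}+\dots+x_{k-1}\cdot\nabla_{x_k}$. The automorphism multiplies $x_b$ by $\tau^bE$. The space $\g_{1,b}$ generates the translations in $x_b$, with $D=2b+1$ and $q=2+\frac1b$.
\item The Burgers operator: $d=1$ and $X_0=\partial_t+v\partial_{x_1}+\dots+v^k\partial_{x_k}$. The automorphism multiplies $x_i$ by $\tau E^i$. The space $\g_{k,1}$ generates the translations in $x_k$, with $D=q=k+2$.
\end{enumerate}
\end{example}

Let $\Lambda=\Lambda_{\tau,E}$ with $\tau>0$ and $E$ symmetric. Then
\begin{equation}\label{eq:chain}
X_0(f\circ\Lambda)=\tau(X_0f)\circ\Lambda,\quad
\nabla(f\circ\Lambda)=E(\nabla f)\circ\Lambda,\quad
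\Delta^h(f\circ\Lambda)=(\Delta^{\Lambda h}f)\circ\Lambda .
\end{equation}
By multilinearity, $\Lambda$ preserves $\g_{a,b}$, and there is a constant $C_0$ such that
\begin{equation}\label{eq:C0}
|\Lambda^{-1}h|\le C_0\,\tau^{-b}\|E^{-1}\|^a|h|,\qquad h\in\g_{a,b}.
\end{equation}
The kinetic dilations are $\delta_r=\Lambda_{r^2,r\id}$. Their Jacobian is $r^{\homd}$ with $\homd>2$, and $\delta_rh=r^Dh$ on $\g_{a,b}$.

Let $|\zeta|$ be the Carnot--Carath\'eodory distance from $\zeta\in\G$ to the identity, for the metric in which all of $X_0,\dots,X_d$ are orthonormal. Then $|\zeta^{-1}|=|\zeta|$ and $|\zeta\circ\zeta'|\le|\zeta|+|\zeta'|$. The ball $B_r=\{|\zeta|<r\}$ equals $\Lambda_{r,r\id}B_1$, so its volume is proportional to a power of $r$.

A \emph{shape} is a matrix $N=\diag(\tau^{-2},E^{-2})$ with $\tau>0$ and $E$ symmetric positive definite. Sums and positive multiples of shapes are shapes. We write $\Lambda_N=\Lambda_{\tau,E}$ and $|\zeta|_N=|\Lambda_N^{-1}\zeta|$. This is the Carnot--Carath\'eodory norm for the quadratic form $N$. Therefore
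\begin{equation}\label{eq:mono}
N\le c^2N'\quad\Longrightarrow\quad|\zeta|_N\le c\,|\zeta|_{N'} .
\end{equation}
In particular, $|\delta_r\zeta|\le\max\{r,r^2\}|\zeta|$.

\subsection{Kinetic mollification with cancellation}

For a scalar or vector kernel $J$ we set
\[
T_JF(z)=\int_\G J(\zeta)\cdot F(z\circ\zeta)\dd\zeta,\qquad
[J]=\|J\|_{\L^1}+\sup_{|\zeta|>0}\frac{\|J(\,\cdot\circ\zeta)-J\|_{\L^1}}{|\zeta|^{1/4}} .
\]

\begin{lemma}\label{lem:rep}
There is $C_1\ge1$ with the following property. Let $\frac12\le|\vartheta|\le14$, let $n\ge0$ be an integer, and let $h\in\g_{a,b}$ with $|h|\le C_0$. Then there are kernels $J_0,J_1,J_2$, vanishing outside $B_{C_14^n}$, with
\[
[J_0]\lesssim1,\qquad\|J_1\|_{\L^1}\lesssim1,\qquad[J_2]\lesssim4^{-n},
\]
such that all smooth $F,R_0,R_1$ with $X_0F-\vartheta\nabla\cdot\nabla F=\nabla\cdot R_0+R_1$ satisfy
\begin{equation}\label{eq:rep}
\Delta^hF=T_{J_0}R_0+T_{J_1}R_1+T_{J_2}\nabla F .
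\end{equation}
\end{lemma}

\begin{proof}
Write $g_r=r^{-\homd}g\circ\delta_{1/r}$ and $\widetilde\Delta^hg(\zeta)=g(\exp(-h)\circ\zeta)-g(\zeta)$. For test functions $g$ we have
\[
\Delta^hT_gF=T_{\widetilde\Delta^hg}F,\qquad T_g(X_iF)=-T_{X_ig}F .
\]
If $g$ ranges over a bounded subset of $\Cc(\G)$, then, as $D\ge3$,
\[
\|\widetilde\Delta^hg_r\|_{\L^1}\lesssim\min\{1,r^{-3}\},\qquad
\|g_r(\,\cdot\circ\zeta)-g_r\|_{\L^1}\lesssim|\delta_{1/r}\zeta|\le\max\{1,r^{-2}\}|\zeta| .
\]
Left and right translations commute. Taking the geometric mean of the two bounds with weights $\frac34$ and $\frac14$, we get
\begin{equation}\label{eq:ker}
[\widetilde\Delta^hg_r]\lesssim\min\{r^{-\frac12},r^{-\frac94}\}\quad(r>0),\qquad[g_r]\lesssim1\quad(r\ge1).
\end{equation}

The operator $\cL=X_0-\vartheta\nabla\cdot\nabla$ and its transpose $\cL^*$ are hypoelliptic by \cite{Hor}. They are left-invariant and homogeneous of degree $2<\homd$. By \cite[Theorem 2.1]{Fol}, $\cL^*$ therefore has a fundamental solution $\Gamma$ which is smooth away from the identity and homogeneous of degree $2-\homd$. On the kinetic group it is Kolmogorov's Gaussian kernel, up to a sign or a time reversal. Changing $\vartheta$ amounts to composing $\Gamma$ with some $\Lambda_{\tau,\id}$ and multiplying by a constant. Hence all bounds below are uniform in $\vartheta$.

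Fix $\chi\in\Cc(\G)$ equal to $1$ near the identity, and put $\rho=2^n$. Then $\cL^*(\chi\Gamma)$ equals the Dirac mass minus a test function $K$. With the test function $g=(\chi-\chi\circ\delta_2)\Gamma$ we have $\rho^2(\chi\Gamma)_\rho=\sum_{r\le\rho}r^2g_r$, where $r$ runs over integer powers of $2$. Applying this kernel to $\cL F$ gives
\begin{equation}\label{eq:defect}
F-T_{K_\rho}F=\sum_{r\le\rho}\bigl(r^2\,T_{g_r}R_1-r\,T_{(\nabla g)_r}R_0\bigr).
\end{equation}
Now apply $\Delta^h$. The right-hand side gives admissible contributions to $J_1$ and $J_0$, because
\[
\sum_rr^2\|\widetilde\Delta^hg_r\|_{\L^1}+\sum_rr\,[\widetilde\Delta^h(\nabla g)_r]\lesssim1 .
\]

It remains to treat $\Delta^hT_{K_\rho}F=\rho^{-D}T_{k_\rho}F$, where $k=\rho^D\widetilde\Delta^{\rho^{-D}h}K$. The function $k$ has integral zero and stays in a bounded subset of $\Cc(\G)$. In exponential coordinates it is thus the Euclidean divergence of a test vector field with uniform bounds. Expand this field in a basis of $\g$ consisting of the $X_i$ and iterated commutators. The basis fields $Y$ are divergence free, so $k=\sum_YY\psi_Y$, where $\psi_Y$ are the coefficients. Multiplying out the commutators, we obtain $k=X_0\phi_0+\nabla\cdot\phi$, with $\phi_0$ and $\phi$ in bounded sets of test functions. Integration by parts and the equation for $F$ give
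\[
\Delta^hT_{K_\rho}F=\rho^{1-D}T_{(\nabla\phi_0)_\rho}(R_0+\vartheta\nabla F)-\rho^{1-D}T_{\phi_\rho}\nabla F-\rho^{2-D}T_{(\phi_0)_\rho}R_1 .
\]
Since $\rho^{1-D}\le4^{-n}$, these kernels are admissible by \eqref{eq:ker}. The statement on supports follows from $|\delta_r\zeta|\le\rho^2|\zeta|$ for $r\le\rho$.
\end{proof}

\subsection{Intrinsic shapes}

For a scale $r>0$, a level $\lambda>0$ and a vector $\xi\in\R^d$, put
\begin{equation}\label{eq:shape}
\sigma=|\xi|+\lambda,\quad H=\xi\otimes\xi+\lambda\sigma\,\id,\quad
\tau=r^2\Bigl(\frac{\sigma^2}{\lambda}\Bigr)^{\gamma},\quad E=(\tau\lambda)^{\frac12}H^{-\frac12},
\end{equation}
and let $N(r,\lambda,\xi)=\diag(\tau^{-2},E^{-2})$. These shapes have the following properties.
\begin{enumerate}[itemsep=0.1cm]
\item[\textbf{(N1)}] If $h\in\g_{a,b}$ and $|h|\le r^D$, then $|\Lambda_{\tau,E}^{-1}h|\le C_0$.
\item[\textbf{(N2)}] We have $\tau^{-1}E^2=\lambda H^{-1}$, and
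\[
\tau E^{-1}=r\sigma^\gamma\lambda^{-1/q'}H^{\frac12},\qquad E=r\sigma^\gamma\lambda^{-1/q'}\,\lambda H^{-\frac12}.
\]
\item[\textbf{(N3)}] If $\Theta\ge1$, then $\Theta^2N(r,\lambda,\xi)\le N(r/\Theta,\lambda,\xi)\le\Theta^4N(r,\lambda,\xi)$.
\item[\textbf{(N4)}] There is $C_2\ge1$ such that, whenever $\frac12\le\lambda'/\lambda\le2$ and $|\xi'-\xi|^2\le\lambda\sigma$,
\[
C_2^{-1}N(r,\lambda,\xi)\le N(r,\lambda',\xi')\le C_2N(r,\lambda,\xi).
\]
\end{enumerate}
Indeed, $\|H\|\le\sigma^2$ gives $\tau^{-b}\|E^{-1}\|^a\le\tau^{-D/2}(\sigma^2/\lambda)^{a/2}=r^{-D}$, so \textbf{(N1)} follows from \eqref{eq:C0}. Properties \textbf{(N2)} and \textbf{(N3)} are read off from \eqref{eq:exp} and \eqref{eq:shape}. In \textbf{(N4)} we have $|\xi'-\xi|\le\lambda+\frac12|\xi|$, so $\sigma'\approx\sigma$. Then $|(\xi'-\xi)\cdot w|^2\le\lambda\sigma|w|^2\approx\lambda'\sigma'|w|^2$ shows that $H'\approx H$.

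For $\nu=(\xi,\eta)$ and $\nu'=(\xi',\eta')$ in $\R^{2d}$ we write $\kappa=\xi\cdot\eta$, $\kappa'=\xi'\cdot\eta'$ and
\[
\cE_\lambda(\nu,\nu')=|\kappa'-\kappa|+|\nu'-\nu|^2+\lambda^{\frac12}|\eta'-\eta|+\Bigl(\frac{\lambda}{|\xi|+\lambda}\Bigr)^{\frac12}|\xi'-\xi| .
\]
The next lemma chooses a diffusion matrix fitted to $\nu$.

\begin{lemma}\label{lem:matrix}
Let $|\nu|\le1$, $0<\lambda\le2$ and $|\kappa|\le2\lambda$. There is a matrix $A=\Omega+\vartheta\lambda H^{-1}$, with $\Omega$ antisymmetric and $\frac12\le|\vartheta|\le14$, such that for all $|\nu'|\le1$,
\begin{align}
\lambda|H^{-\frac12}\xi'|&\le\cE_\lambda(\nu,\nu')+\lambda,\label{eq:mat1}\\
|H^{\frac12}(\eta'-A\xi')|&\lesssim\cE_\lambda(\nu,\nu')+\lambda\one_{\{|\kappa|<\lambda/2\}}.\label{eq:mat2}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{eq:mat1} follows from $|H^{-1/2}\xi|\le1$ and $H\ge\lambda\sigma\,\id$.

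If $|\xi|<\lambda/2$, then $|\kappa|<\lambda/2$ and $|H^{1/2}\eta'|\le\sigma\le2\lambda$. With $A=\lambda H^{-1}$, \eqref{eq:mat2} then follows from \eqref{eq:mat1}.

Let $|\xi|\ge\lambda/2$, so that $\sigma\le3|\xi|$. Define
\[
\Omega w=\frac{(\xi\cdot w)\eta-(\eta\cdot w)\xi}{|\xi|^2},\qquad
\vartheta_0=\frac\kappa\lambda\Bigl(1+\frac{\lambda\sigma}{|\xi|^2}\Bigr),\qquad
A_0=\Omega+\vartheta_0\lambda H^{-1}.
\]
Then $|\kappa|/\lambda\le|\vartheta_0|\le14$ and $\|A_0\|\lesssim1/\sigma$. Since $\vartheta_0\lambda H^{-1}\xi=\kappa\xi/|\xi|^2$, we have
\[
A_0\xi=\eta,\qquad A_0^T\xi=-\eta+2\kappa\xi/|\xi|^2 .
\]
Put $\dot\xi=\xi'-\xi$, $\dot\eta=\eta'-\eta$ and $w=\eta'-A_0\xi'=\dot\eta-A_0\dot\xi$. Then
\[
\xi\cdot w=\xi\cdot\dot\eta+\eta\cdot\dot\xi-2\kappa\frac{\xi\cdot\dot\xi}{|\xi|^2}
=\kappa'-\kappa-\dot\xi\cdot\dot\eta-2\kappa\frac{\xi\cdot\dot\xi}{|\xi|^2}.
\]
The last term has modulus at most $12(\lambda/\sigma)|\dot\xi|\le12(\lambda/\sigma)^{1/2}|\dot\xi|$. Also, as $\sigma\le3$,
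\[
(\lambda\sigma)^{\frac12}|w|\lesssim\lambda^{\frac12}|\dot\eta|+(\lambda/\sigma)^{\frac12}|\dot\xi| .
\]
Hence $|H^{1/2}w|\le|\xi\cdot w|+(\lambda\sigma)^{1/2}|w|\lesssim\cE_\lambda(\nu,\nu')$. If $|\kappa|\ge\lambda/2$, we take $\vartheta=\vartheta_0$. Otherwise we take $\vartheta=1$. This changes the left-hand side of \eqref{eq:mat2} by at most $15\lambda|H^{-1/2}\xi'|$, which is controlled by \eqref{eq:mat1}.
\end{proof}

\subsection{A martingale inequality}

The point of the following lemma is that one sequence $(e_k)$ serves all levels $\lambda$.

\begin{lemma}\label{lem:mart}
Let $\nu_k=(\xi_k,\eta_k)$, $k\ge0$, be a martingale for a filtration $(\cF_k)$, with $|\nu_k|\le1$. Put $\kappa_k=\xi_k\cdot\eta_k$. There is a nondecreasing sequence of numbers $0\le e_k\lesssim1$ such that, for all $k\le l$ and $0<\lambda\le2$,
\[
\EE\Bigl[\one_{\{|\kappa_k|\le2\lambda\}}\,(|\xi_k|+\lambda)^\gamma\,\cE_\lambda(\nu_k,\nu_l)\Bigr]
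\lesssim(e_l-e_k)+\lambda^{\frac12}(e_l-e_k)^{\frac12}.
\]
\end{lemma}

\begin{proof}
Let $x_k$ be either $\kappa_k$ or a fixed component of $\xi_k$. Let $(\tilde x_k)$ be an independent copy of this process, put $\Psi(x,\tilde x)=(x^2+\tilde x^2)^{1/2}$, and define
\[
e_k^x=\EE|x_k|+\EE\Psi(x_k,\tilde x_k)+4\,\EE|\nu_k|^2 .
\]
Fix $k\le l$ and let $V=\EE|\nu_l-\nu_k|^2=\EE|\nu_l|^2-\EE|\nu_k|^2$. The conditional expectation $\EE[x_l-x_k\mid\cF_k]$ equals either $\EE[(\xi_l-\xi_k)\cdot(\eta_l-\eta_k)\mid\cF_k]$ or $0$. Thus
\begin{equation}\label{eq:drift}
\EE\bigl|\EE[x_l-x_k\mid\cF_k]\bigr|\le V .
\end{equation}

Put $w=-\sgn(x_k)(x_l-x_k)$, where $\sgn0=1$. Then $|x_l|=|x_k|-w+2(w-|x_k|)_+$, and \eqref{eq:drift} gives
\[
\EE|x_l|-\EE|x_k|\ge2\,\EE(w-|x_k|)_+-V .
\]
For $u>0$ let $I_u=\{x\in\R:u/2<|x|\le u\}$. The function $\Psi$ is convex and $1$-Lipschitz, and $\partial_1^2\Psi=\tilde x^2\Psi^{-3}\gtrsim1/u$ on $[-2u,2u]\times I_u$. With the convention $\partial_1\Psi(0,0)=0$ and an absolute constant $c>0$, it follows that
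\[
\Psi(x_l,\tilde x_k)-\Psi(x_k,\tilde x_k)\ge\partial_1\Psi(x_k,\tilde x_k)(x_l-x_k)+\frac cu\one_{I_u}(x_k)\one_{I_u}(\tilde x_k)\min\{|w|,u\}^2 .
\]
Set $W_u=\EE[\one_{I_u}(x_k)\min\{|w|,u\}]$. By independence, the Cauchy--Schwarz inequality and \eqref{eq:drift},
\[
\EE\Psi(x_l,\tilde x_k)-\EE\Psi(x_k,\tilde x_k)\ge\frac cuW_u^2-V .
\]
In the same way, convexity in the second variable gives $\EE\Psi(x_l,\tilde x_l)-\EE\Psi(x_l,\tilde x_k)\ge-V$. Adding up, we find for every $u>0$ that
\[
e_l^x-e_k^x\ge V+2\,\EE(w-|x_k|)_++\frac cuW_u^2 .
\]

Let $e_k$ be the sum of the $d+1$ sequences $e_k^x$. It is nondecreasing and bounded. Write $G=e_l-e_k$. Since
\[
|w|=2w_+-w\le2\min\{|w|,|x_k|\}+2(w-|x_k|)_+-w,
\]
we obtain for all $y>0$, using \eqref{eq:drift} once more,
\begin{equation}\label{eq:local}
\EE\bigl[\one_{\{|x_k|\le y\}}|x_l-x_k|\bigr]\le2\sum_{n\ge0}W_{2^{-n}y}+G\lesssim G+(yG)^{\frac12}.
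\end{equation}

We have $\sigma_k:=|\xi_k|+\lambda\le3$. The first term of $\cE_\lambda$ is handled by \eqref{eq:local} with $x=\kappa$ and $y=2\lambda$. The second and third are handled by $V\le G$. For the fourth, split according to $y\le\sigma_k<2y$, where $y=2^n\lambda\le3$ and $n\ge0$. By \eqref{eq:local} for the components of $\xi$, the contribution of one such $y$ is
\[
\lesssim y^\gamma(\lambda/y)^{\frac12}\bigl(G+(yG)^{\frac12}\bigr)\le y^\gamma\bigl(G+(\lambda G)^{\frac12}\bigr).
\]
The sum of the factors $y^\gamma$ is bounded because $\gamma>0$.
\end{proof}

\section{Transfer-of-regularity in \texorpdfstring{$\L^1$}{L1}-based Besov spaces}\label{sec:main}

We now prove the endpoint estimate. We allow a lower-order source $S_1$, so that the result can be localised.

\begin{theorem}\label{thm:main}
Let $\G$ be a group of kinetic type, let $a,b\ge1$, and put $D=a+2b$ and $q=D/b$. There is $C>0$ with the following property. Let $f\in\L^1_{\rm loc}(\G)$ satisfy
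\[
X_0f=\nabla\cdot S_0+S_1
\]
in the sense of distributions, where $\nabla f$, $S_0$ and $S_1$ are finite measures. Then, for all $R>0$,
\begin{equation}\label{eq:main}
\left(\int_0^R\Bigl(\frac{\omega_f(r^D)}{r}\Bigr)^q\frac{\dd r}{r}\right)^{1/q}
\le C\bigl(\|\nabla f\|_{\cM}+\|S_0\|_{\cM}+R\,\|S_1\|_{\cM}\bigr).
\end{equation}
\end{theorem}

\begin{remark}\label{rem:local}
Suppose that the equation holds only in an open set, with locally finite measures. For a test function $\chi$ supported in that set,
\[
X_0(\chi f)=\nabla\cdot(\chi S_0)+\bigl(\chi S_1-\nabla\chi\cdot S_0+fX_0\chi\bigr),
\]
so the theorem applies to $\chi f$. In particular, $\|\Delta^h(\chi f)\|_{\L^1}=o(|h|^{1/D})$ as $h\to0$, even when the measures are singular.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\noindent
\textbf{Step 1: reductions.}
We may replace $f$ by the smooth functions $\int\phi(\zeta)f(\zeta\circ z)\dd\zeta$, where $\phi\ge0$ runs through an approximate identity in $\Cc(\G)$, and treat $S_0$ and $S_1$ likewise. This operation commutes with all $X_i$ and does not increase total variations, and Fatou's lemma applies to the left-hand side of \eqref{eq:main}. So we assume that $f,S_0,S_1$ are smooth and that
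\[
\|\nabla f\|_{\L^1}+\|S_0\|_{\L^1}+\|S_1\|_{\L^1}\le\tfrac12 .
\]
By \eqref{eq:chain} for the dilations $\delta_r$, it suffices to treat one value of $R$.

Choose first $\theta\in(0,1)$ and then $\Theta\ge2$ such that
\begin{equation}\label{eq:const}
\prod_{n\ge1}\frac{\vol(B_{1-\theta^n})}{\vol(B_1)}\ge\frac12,\qquad
\frac{2^8C_2^3}{\Theta^2}\le\frac12\Bigl(\frac{\theta}{4C_1}\Bigr)^2 .
\end{equation}
Put $r_j=\Theta^{-j}$ and $R=r_1$. As $\omega_f$ is nondecreasing, we have to bound the $\ell^q$ norm of $(\omega_f(r_j^D)/r_j)_{j\ge1}$. By duality, it is enough to show that
\begin{equation}\label{eq:goal}
\sum_{j\ge1}\epsilon_j^{1/q'}\,\frac{\omega_f(r_j^D)}{r_j}\lesssim1
\end{equation}
for all nonnegative sequences $(\epsilon_j)_{j\ge0}$ with sum at most $1$. We enlarge $\epsilon_j$ to $\max\{2^{-j},\sup_k2^{-|j-k|}\epsilon_k\}$, and thus assume instead that
\begin{equation}\label{eq:env}
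2^{-j}\le\epsilon_j\le1,\qquad\tfrac12\le\epsilon_{j+1}/\epsilon_j\le2,\qquad\sum_j\epsilon_j\le5 .
\end{equation}

\smallskip
\noindent
\textbf{Step 2: the cells and the martingale.}
Fix a probability density $m>0$ on $\G$ with $m\ge|(\nabla f,S_0)|$. Put $\nu=(\nabla f,S_0)/m$ and $m(Q)=\int_Qm$. To a sequence $y_1,y_2,\dots$ in $\G$ we attach open cells $Q_l$, vectors $\nu_l$, and shapes $M_l$ and $N_{l+1}$. We start from $Q_0=\G$ and $N_0=0$, and set for $l\ge0$
\begin{gather*}
\nu_l=(\xi_l,\eta_l)=\frac1{m(Q_l)}\int_{Q_l}\nu\,m,\qquad M_l=N(r_l,\epsilon_l,\xi_l),\\
N_{l+1}=2^8N_l+M_l,\qquad Q_{l+1}=Q_l\cap\bigl\{z:|y_{l+1}^{-1}\circ z|_{N_{l+1}}<1\bigr\}.
\end{gather*}
If $Q_l$ is empty, we put $\nu_l=0$. Note that $Q_l$, $\nu_l$, $M_l$ and $N_{l+1}$ depend only on $y_1,\dots,y_l$.

Let $U_1,U_2,\dots$ be independent and uniformly distributed on $B_1$. For $z\in\G$, let $\PP_z$ be the law of the sequence defined recursively by
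\[
y_l=z\circ(\Lambda_{N_l}U_l)^{-1}.
\]
Given the earlier points, $y_l$ is uniformly distributed on $\{y:|y^{-1}\circ z|_{N_l}<1\}$. Hence, under $\PP_z$,
\begin{equation}\label{eq:law}
(y_1,\dots,y_l)\ \text{ has law }\ \one_{Q_l}(z)\dd\varpi_l,\qquad\text{where}\quad
\dd\varpi_l=\prod_{k=1}^l\frac{\dd y_k}{\vol(\Lambda_{N_k}B_1)} .
\end{equation}
The measure $\varpi_l$ does not depend on $z$.

Now draw a point $Z$ with density $m$, and then the sequence $(y_l)$ according to $\PP_Z$. We write $\EE$ for the resulting expectation and $\cF_l$ for the $\sigma$-algebra generated by $y_1,\dots,y_l$. By \eqref{eq:law}, $(y_1,\dots,y_l)$ now has law $m(Q_l)\dd\varpi_l$, and the conditional density of $Z$ given $\cF_l$ is $m\one_{Q_l}/m(Q_l)$. Therefore
\[
\nu_l=\EE[\nu(Z)\mid\cF_l]
\]
is a martingale with $|\nu_l|\le1$. Let $\kappa_l$ and $e_l$ be as in Lemma \ref{lem:mart}.

\smallskip
\noindent
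\textbf{Step 3: a stopping time.}
Fix $j\ge1$ and $h\in\g_{a,b}$ with $|h|\le r_j^D$. Put $\lambda_k=2^{j-k}\epsilon_j$. Let $\iota$ be the first $k\ge1$ for which
\[
|\kappa_k|>\lambda_k,\qquad\text{or}\qquad|\xi_k-\xi_{k-1}|^2>\lambda_k(|\xi_{k-1}|+\lambda_k),\qquad\text{or}\qquad k=j .
\]
In this step and the next we fix $y_1,\dots,y_i$ with $\iota=i$, and write
\[
n=j-i,\qquad\lambda=\lambda_i=2^n\epsilon_j,\qquad N^*=N(r_j,\lambda,\xi_{i-1}).
\]
The symbols $\sigma,H,\tau,E$ refer to $N^*$, and $\Lambda=\Lambda_{N^*}$. We have
\begin{equation}\label{eq:stop}
\lambda\le2,\qquad|\kappa_{i-1}|\le2\lambda,\qquad
\lambda\one_{\{|\kappa_{i-1}|<\lambda/2\}}\le\epsilon_j+2\,\cE_\lambda(\nu_{i-1},\nu_i).
\end{equation}
The first and third inequalities follow from whichever of the three stopping conditions holds at $i$. The second holds for $i\ge2$ because we did not stop at $i-1$, and for $i=1$ because $\lambda_0\ge1$.

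We next compare $N^*$ with the shapes that define the cells. Let $0\le k<i$. By \eqref{eq:env}, at most $2(j-k)$ applications of \textbf{(N4)} lead from the pair $(\epsilon_k,\xi_k)$ to $(\lambda_{k+1},\xi_k)$. For each $k'$ with $k<k'<i$, one more application leads from $(\lambda_{k'},\xi_{k'-1})$ to $(\lambda_{k'+1},\xi_{k'})$, because we did not stop at $k'$. Together with \textbf{(N3)} this gives
\begin{equation}\label{eq:comp}
(C_2^3\Theta^4)^{-(j-k)}N^*\le M_k\le(C_2^3\Theta^{-2})^{j-k}N^*,\qquad0\le k<i .
\end{equation}

Recall that $N_l=\sum_{k<l}2^{8(l-1-k)}M_k$. The upper bound in \eqref{eq:comp} and \eqref{eq:const} yield
\[
N_l\le\Bigl(\frac\theta{4C_1}\Bigr)^{2(j-l+1)}N^*,\qquad1\le l\le i .
\]
By \eqref{eq:mono}, every $\zeta\in\Lambda B_{C_14^n}$ then satisfies $|\zeta|_{N_l}\le\theta^{j-l+1}$ for $1\le l\le i$. Define the inner part of the cell by
\[
Q_i^\circ=\bigl\{z:|y_l^{-1}\circ z|_{N_l}<1-\theta^{j-l+1}\ \text{ for }1\le l\le i\bigr\}.
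\]
The triangle inequality shows that
\begin{equation}\label{eq:pad}
Q_i^\circ\circ\Lambda B_{C_14^n}\subset Q_i .
\end{equation}

Let $\beta$ be the least integer with $2^{8\beta}\ge C_2^3\Theta^4$, and put $l_0=i+\beta(n+1)$. For $l\ge i$ we have $N_l\ge2^{8(l-i)}M_{i-1}$, whatever the later points are. The lower bound in \eqref{eq:comp} with $k=i-1$ therefore gives $N_l\ge2^{8(l-l_0)}N^*$. Since $Z\in Q_l$, we conclude from \eqref{eq:mono} that
\begin{equation}\label{eq:future}
|y_l^{-1}\circ Z|_{N^*}^{1/4}\le2^{l_0-l},\qquad l\ge l_0 .
\end{equation}

\smallskip
\noindent
\textbf{Step 4: the estimate on one cell.}
We may assume that $Q_i$ is not empty. By \eqref{eq:stop}, Lemma \ref{lem:matrix} applies to $\nu_{i-1}$ and $\lambda$. Let $A=\Omega+\vartheta\lambda H^{-1}$ be the matrix it provides. By \textbf{(G1)} we have $\nabla\cdot(\Omega\nabla f)=0$. So, by \eqref{eq:chain} and \textbf{(N2)}, the function $F=f\circ\Lambda$ satisfies
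\[
X_0F-\vartheta\nabla\cdot\nabla F=\nabla\cdot\bigl(\tau E^{-1}(S_0-A\nabla f)\circ\Lambda\bigr)+\tau S_1\circ\Lambda .
\]
By \textbf{(N1)}, we can apply Lemma \ref{lem:rep} to $F$ with the increment $\Lambda^{-1}h$ and our value of $n$. Put
\[
\varphi=\one_{Q_i^\circ}\sgn(\Delta^hf),\qquad
\Phi_k(z)=\int_\G\varphi(z\circ\Lambda\zeta^{-1})\,J_k(\zeta)\dd\zeta,\quad k=0,1,2 .
\]
The functions $\Phi_k$ vanish outside $Q_i$ by \eqref{eq:pad}. From \eqref{eq:rep} and Fubini's theorem we get
\begin{equation}\label{eq:dual}
\int_{Q_i^\circ}|\Delta^hf|=\int_{Q_i}\Bigl(\Phi_0\cdot\tau E^{-1}(S_0-A\nabla f)+\Phi_2\cdot E\nabla f+\tau\Phi_1S_1\Bigr).
\end{equation}
We have $|\Phi_k|\le\|J_k\|_{\L^1}$. Moreover, replacing $z$ by $z\circ\Lambda\zeta'$ in $\Phi_k$ amounts to replacing $J_k$ by $J_k(\,\cdot\circ\zeta')$. Thus
\[
|\Phi_k(z')-\Phi_k(z)|\le[J_k]\,|z^{-1}\circ z'|_{N^*}^{1/4},\qquad k=0,2 .
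\]

This continuity allows us to replace $\nu$ by its averages. Let $k\in\{0,2\}$. By \eqref{eq:future},
\[
\Phi_k(Z)=\Phi_k(y_{l_0})+\sum_{l>l_0}\bigl(\Phi_k(y_l)-\Phi_k(y_{l-1})\bigr).
\]
The term with index $l$ is $\cF_l$-measurable and bounded by $3[J_k]2^{l_0-l}$. Consequently, for every linear map $P\colon\R^{2d}\to\R^d$ determined by $y_1,\dots,y_i$,
\begin{align*}
\Bigl|\int_{Q_i}\Phi_k\cdot P(\nabla f,S_0)\Bigr|
&=m(Q_i)\,\bigl|\EE[\Phi_k(Z)\cdot P\nu(Z)\mid\cF_i]\bigr|\\
&\le3[J_k]\,m(Q_i)\sum_{l\ge l_0}2^{l_0-l}\,\EE\bigl[|P\nu_l|\bigm|\cF_i\bigr].
\end{align*}
We use this for the first two terms in \eqref{eq:dual}. By \textbf{(N2)}, Lemma \ref{lem:matrix}, \eqref{eq:stop} and $4^{-n}\lambda\le\epsilon_j$,
\begin{align*}
&\frac{\epsilon_j^{1/q'}}{r_j}\Bigl(|\tau E^{-1}(\eta_l-A\xi_l)|+4^{-n}|E\xi_l|\Bigr)\\
&\qquad=2^{-n/q'}\sigma^\gamma\Bigl(|H^{\frac12}(\eta_l-A\xi_l)|+4^{-n}\lambda|H^{-\frac12}\xi_l|\Bigr)
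\lesssim2^{-n/q'}\,\Xi_{i,l},
\end{align*}
where
\[
\Xi_{i,l}=\epsilon_j+\sigma^\gamma\cE_\lambda(\nu_{i-1},\nu_i)+\sigma^\gamma\cE_\lambda(\nu_{i-1},\nu_l).
\]
For the third term in \eqref{eq:dual}, note that $\epsilon_j^{1/q'}\tau/r_j=r_j\sigma^{2\gamma}\epsilon_j^{1/q'}\lambda^{-\gamma}\lesssim r_j$, since $\gamma\le1/q'$ and $\epsilon_j\le\min\{1,\lambda\}$. Altogether,
\begin{equation}\label{eq:cell}
\frac{\epsilon_j^{1/q'}}{r_j}\int_{Q_i^\circ}|\Delta^hf|
\lesssim2^{-n/q'}m(Q_i)\sum_{u\ge0}2^{-u}\,\EE[\Xi_{i,l_0+u}\mid\cF_i]+r_j\int_{Q_i}|S_1| .
\end{equation}

\smallskip
\noindent
\textbf{Step 5: summation over cells and scales.}
Under $\PP_z$ we have $|y_l^{-1}\circ z|_{N_l}=|U_l|$. Hence $z\in Q_\iota^\circ$ as soon as $|U_l|<1-\theta^{j-l+1}$ for all $1\le l\le j$. By \eqref{eq:const} this has probability at least $\frac12$, for every $z$. So \eqref{eq:law} gives
\[
\frac12\|\Delta^hf\|_{\L^1}\le\sum_{i=1}^j\int_{\{\iota=i\}}\int_{Q_i^\circ}|\Delta^hf|\dd z\dd\varpi_i,\qquad
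\sum_{i=1}^j\int_{\{\iota=i\}}\int_{Q_i}|S_1|\dd z\dd\varpi_i=\|S_1\|_{\L^1}.
\]
We insert \eqref{eq:cell}, recall that $m(Q_i)\dd\varpi_i$ is the law of $(y_1,\dots,y_i)$, and take the supremum over $h$. With $i=j-n$ this yields
\[
\epsilon_j^{1/q'}\frac{\omega_f(r_j^D)}{r_j}\lesssim r_j+\sum_{n=0}^{j-1}\sum_{u\ge0}2^{-n/q'-u}\,\EE\bigl[\one_{\{\iota=i\}}\Xi_{i,l_0+u}\bigr].
\]
Put
\[
G_{j,n,u}=e_{l_0+u}-e_{i-1}=e_{j-n+\beta(n+1)+u}-e_{j-n-1}.
\]
By \eqref{eq:stop}, the event $\{\iota=i\}$ is contained in $\{|\kappa_{i-1}|\le2\lambda_i\}$, and it is empty unless $\lambda_i\le2$. Lemma \ref{lem:mart} therefore gives
\[
\EE\bigl[\one_{\{\iota=i\}}\Xi_{i,l_0+u}\bigr]\lesssim\epsilon_j+G_{j,n,u}+(2^n\epsilon_jG_{j,n,u})^{\frac12}\lesssim2^{n/2}(\epsilon_j+G_{j,n,u}).
\]
The sequence $(e_k)$ is nondecreasing, bounded and independent of $j$. Hence $\sum_{j>n}G_{j,n,u}\lesssim n+u+1$. Since $\frac1{q'}-\frac12=\frac\gamma2$, we arrive at
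\[
\sum_{j\ge1}\epsilon_j^{1/q'}\frac{\omega_f(r_j^D)}{r_j}\lesssim1+\sum_{n,u\ge0}2^{-\gamma n/2-u}(n+u+1)\lesssim1 .
\]
This is \eqref{eq:goal}.
\end{proof}

Without the lower-order source, the estimate has a scale-invariant form.

\begin{coro}\label{cor:mult}
If $S_1=0$ in Theorem \ref{thm:main}, then
\[
\int_0^\infty\Bigl(\frac{\omega_f(r^D)}r\Bigr)^q\frac{\dd r}r\lesssim\|\nabla f\|_{\cM}^{q-1}\,\|S_0\|_{\cM}.
\]
In particular, \eqref{eq:intro} holds for every $f\in\L^1_{\rm loc}(\R^{1+2d})$ which satisfies \eqref{eq:kin} with finite measures $\nabla_vf$ and $S_0$.
\end{coro}

\begin{proof}
Call the left-hand side $I$. Apply Theorem \ref{thm:main} to $f\circ\Lambda_{\tau,\id}$ and let $R\to\infty$. By \eqref{eq:chain}, after cancelling the Jacobian,
\[
\tau^{1/q}I^{1/q}\lesssim\|\nabla f\|_{\cM}+\tau\|S_0\|_{\cM}\qquad\text{for all }\tau>0 .
\]
Dividing by $\tau^{1/q}$ and taking the infimum over $\tau$ proves the estimate. For \eqref{eq:intro}, use Example \ref{ex:groups}(i) and substitute $\ell=r^3$.
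\end{proof}

As an illustration, consider the Burgers equation $\partial_tu+\sum_{i=1}^k\partial_{x_i}\bigl(\frac{u^{i+1}}{i+1}\bigr)=0$ in an open set $\mathcal O\subset\R^{1+k}$. A bounded weak solution has \emph{finite entropy production} if the function $f=\one_{\{0<v<u\}}-\one_{\{u<v<0\}}$ satisfies
\[
(\partial_t+v\partial_{x_1}+\dots+v^k\partial_{x_k})f=\partial_v\mu
\]
for a locally finite signed measure $\mu$ on $\mathcal O\times\R$.

\begin{coro}\label{cor:burgers}
For every such solution $u$ and every $\chi\in\Cc(\mathcal O)$,
\[
\int_0^1\sup_{|h|\le\ell}\|\Delta^h_{x_k}(\chi u)\|_{\L^1}^{k+2}\,\frac{\dd\ell}{\ell^2}<\infty .
\]
\end{coro}

\begin{proof}
The function $f$ has bounded support in $v$, and its variation in $v$ is at most $2$ for each $(t,x)$. By Remark \ref{rem:local}, with an additional cut-off in $v$, Theorem \ref{thm:main} applies to $\chi f$ on the group of Example \ref{ex:groups}(iii). It remains to note that $\chi u=\int\chi f\dd v$.
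\end{proof}

\section{Optimality of the summability index}\label{sec:sharp}

We show that every finite sequence in the unit ball of $\ell^q$ is realised on suitable scales. The assumption of the next theorem holds in all three cases of Example \ref{ex:groups}.

\begin{theorem}\label{thm:sharp}
Let $\G$ be a group of kinetic type, and suppose that $\g_{a,b}$ contains a nonzero iterated commutator of $X_0$ and $X_1$ alone. Let $c_1,\dots,c_n>0$ with $\sum_kc_k^q\le1$. Then there are smooth, compactly supported $f$ and $S_0$ with
\[
X_0f=\nabla\cdot S_0,\qquad\|f\|_{\L^1}+\|\nabla f\|_{\L^1}+\|S_0\|_{\L^1}\lesssim1,
\]
and scales with $r_1\le\frac12$ and $0<r_{k+1}\le\frac12r_k$, such that
\[
\omega_f(r_k^D)\gtrsim c_kr_k,\qquad k=1,\dots,n .
\]
Consequently, the index $q$ in \eqref{eq:main} cannot be replaced by a smaller one. On the kinetic group, $\|\nabla_vf\|_{\L^1}$ and $\|S_0\|_{\L^1}$ do not control $\|f\|_{\dot{\mathrm B}^{1/3}_{1,\tilde q}}$ for any $\tilde q<3$.
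\end{theorem}

\begin{remark}
These examples are not indicator functions. We do not claim that the index in Corollary \ref{cor:burgers} is optimal within the smaller class of solutions of Burgers' equation.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\noindent
\textbf{Step 1: a bump.}
Let $s$ be the nilpotency step of $\g$, and let $\phi=X_1^sW$ for some nonzero $W\in\Cc(B_1)$. The integral curves of a nonzero element of $\g$ leave every compact set, so $\phi\ne0$ and $X_1\phi\ne0$. We have
\[
X_0X_1^s=\sum_{k=0}^s\binom skX_1^{s-k}\bigl((-\ad X_1)^kX_0\bigr),
\]
and the term $k=s$ vanishes. Hence $X_0\phi=X_1\Sigma$ for some $\Sigma\in\Cc(B_1)$. We normalise $W$ so that $|X_1\phi|\le1$. Then
\begin{equation}\label{eq:riesz}
\int_{B_1}|1+X_1\phi|=\int_{B_1}(1+X_1\phi)=\vol(B_1).
\end{equation}
Let $Y$ be a nonzero multiple of the given commutator, so small that $|Y|\le1$ and that $\Delta^Y\phi$ is supported in $B_1$. Since $\phi$ has compact support, $\Delta^Y\phi\ne0$.

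\smallskip
\noindent
\textbf{Step 2: adding one scale.}
Let $f_0$ be a multiple of $\phi$ with $\|X_1f_0\|_{\L^1}=2$. Suppose that $f_{k-1}\in\Cc(\G)$ has been constructed and that $1\le\|X_1f_{k-1}\|_{\L^1}\le3$. For small $t>0$ let $\Lambda=\Lambda_{\tau,E}$, where
\[
\tau=t^2c_k^{-q},\qquad E=t\diag(1,2^k,\dots,2^k).
\]
Choose a maximal family of points $z_\alpha$ for which the sets $z_\alpha\circ\Lambda B_1$ are disjoint. The sets $z_\alpha\circ\Lambda B_2$ then cover $\G$. For $g\in\Cc(B_1)$ define the finite sum
\[
g^\sharp(z)=\sum_\alpha(X_1f_{k-1})(z_\alpha)\;g\bigl(\Lambda^{-1}(z_\alpha^{-1}\circ z)\bigr).
\]
The function $X_1f_{k-1}$ is uniformly continuous with compact support, and the diameter of $\Lambda B_2$ tends to $0$ with $t$. So, for small $t$, disjointness and the covering property give
\[
\vol(\Lambda B_1)\sum_\alpha|(X_1f_{k-1})(z_\alpha)|\approx1,\qquad\text{and hence}\qquad\|g^\sharp\|_{\L^1}\approx\|g\|_{\L^1}.
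\]
Put $\psi_k=t\phi^\sharp$ and $f_k=f_{k-1}+\psi_k$. By \eqref{eq:chain},
\begin{equation}\label{eq:layer}
X_1\psi_k=(X_1\phi)^\sharp,\qquad X_i\psi_k=2^{-k}(X_i\phi)^\sharp\quad(i\ge2),\qquad X_0\psi_k=X_1\bigl(c_k^q\,\Sigma^\sharp\bigr).
\end{equation}
By \eqref{eq:riesz} and uniform continuity, $\|X_1f_k\|_{\L^1}\to\|X_1f_{k-1}\|_{\L^1}$ as $t\to0$. We take $t=t_k$ so small that these two norms differ by at most $2^{-k}$. This keeps $\|X_1f_k\|_{\L^1}$ in $[1,3]$ for all $k$.

Let $r_k=t_k/c_k$ and $h_k=\Lambda Y$. Since $qb=D$, we have $h_k=\tau^bt_k^aY=r_k^DY$. Moreover,
\[
\|\Delta^{h_k}\psi_k\|_{\L^1}=t_k\|(\Delta^Y\phi)^\sharp\|_{\L^1}\approx t_k,\qquad\|\psi_k\|_{\L^1}\approx t_k .
\]

\smallskip
\noindent
\textbf{Step 3: conclusion.}
Let $f=f_n$. By \eqref{eq:layer} we have $X_0f=\nabla\cdot S_0$, where $S_0$ has only a first component and $\|S_0\|_{\L^1}\lesssim1+\sum_kc_k^q\le2$. Also $\|\nabla f\|_{\L^1}\lesssim1$ and $\|f\|_{\L^1}\lesssim1+\sum_kt_k$.

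As $f_{k-1}$ is smooth and is fixed before $t_k$ is chosen, $\|\Delta^{h_k}f_{k-1}\|_{\L^1}=O(t_k^D)=o(t_k)$. The later layers change $\|\Delta^{h_k}f_k\|_{\L^1}$ by at most $C\sum_{l>k}t_l$. If each $t_k$ is small enough in terms of the previous choices, we therefore have $r_1\le\frac12$, $r_{k+1}\le\frac12r_k$ and
\[
\omega_f(r_k^D)\ge\|\Delta^{h_k}f\|_{\L^1}\gtrsim t_k=c_kr_k .
\]

Finally, take $c_k=n^{-1/q}$ and let $0<\tilde q<q$. Integrating over the disjoint intervals $(r_k,2r_k)$, we find
\[
\int_0^1\Bigl(\frac{\omega_f(r^D)}r\Bigr)^{\tilde q}\frac{\dd r}r\gtrsim n^{1-\tilde q/q},
\]
which tends to infinity with $n$.
\end{proof}

\end{document}
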